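\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Non-existence of strong solutions to It\^o equations with square integrable drift in $\mathbb{R}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $d\neq2$, the equation $dX=b(X)dt+dW$ has a unique strong solution when $b\in L^d(\R^d)$. We show that this is false for $d=2$. The counterexample is an explicit compactly supported drift in $L^2(\R^2)$, smooth away from one point. The weak solution is unique in law, but there is no strong solution from any starting point on any time interval. The main idea is to absorb the gradient part of the drift into a weight which makes the singular point accessible. We also give a counterexample without drift, with a uniformly elliptic diffusion coefficient in $W^{1,2}_{\rm loc}$, and prove that strong solvability holds for all drifts in the Lorentz space $L^{2,r}(\R^2)$, $r\geq1$, if and only if $r=1$.
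\end{abstract}

\noindent {\bf Mathematics Subject Classification.} 60H10, 60H50, 60J60.

\noindent {\bf Keywords.} It\^o equation, Critical drift, Strong solution, Pathwise uniqueness.

\section{Introduction}

A particle diffusing in a rough velocity field $b:\R^d\to\R^d$ is described by the It\^o equation
\begin{align}\label{sde}
dX_t=b(X_t)\,dt+dW_t,\qquad X_0=x_0,
\end{align}
where $W$ is a standard Brownian motion. A basic question is whether the path of the particle is determined by the noise, that is, whether (\ref{sde}) has a strong solution. The Lebesgue space of drifts which is invariant under Brownian scaling is $L^d(\R^d)$.

Strong existence and pathwise uniqueness were proved for bounded $b$ by Zvonkin \cite{Z74} and Veretennikov \cite{V80}, and for $b\in L^p$, $p>d$, by Krylov and R\"ockner \cite{KR05}. After a result for almost every starting point in \cite{BFGM19}, Krylov \cite{K21b} settled the critical case $b\in L^d$ for $d\geq3$. His theorem also allows a bounded, uniformly elliptic $d\times d_1$ diffusion matrix $\sigma$, $d_1\geq d$, with $\nabla\sigma\in L^d$. He points out that the statement is also true for $d=1$ and that the case $d=2$ is open. R\"ockner and Zhao \cite{RZ21} obtained strong solutions for critical time-dependent drifts, including $b\in C([0,T];L^d)$, again for $d\geq3$. They expect similar conclusions for $d=2$ (Remark 1.2(i) in \cite{RZ21}). The extensions to Morrey and form-bounded drifts in \cite{K21c,KM23} also assume $d\geq3$.

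The purpose of this work is to settle the remaining dimension. The answer is negative.

\begin{rmk}
The closest counterexamples known to us concern larger spaces of time-dependent drifts. Hess-Childs and Rowan \cite{HR26} obtained weak uniqueness without strong existence for drifts in $L^\infty_tC^\alpha_x$, $\alpha<0$. Luo and Zhao \cite{LZ26} did so for a divergence-free drift in $L^\infty_tL^d_x$. Our drift does not depend on time, and it lies in the class for which the positive result holds in every other dimension.
\end{rmk}

Our starting point is an idea that Hsieh and Yu \cite{HY21} applied to the planar Poisson--Nernst--Planck system with point charges. They absorb a gradient drift with point singularities into a weight and measure the remaining drift in the weighted spaces. We use this idea in the opposite direction. We choose a weight whose logarithmic gradient is square integrable, but which is so large that a square integrable rotation has infinite weighted energy.

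\subsection{Reformulation}

We identify $\R^2$ with $\mathbb{C}$ and write $x\cdot y=\re(x\bar y)$, $B_r=\{|x|<r\}$ and $\ell(x)=\log(1/|x|)$. Let $\chi$ be a smooth radial function with $0\leq\chi\leq1$, supported in $B_{1/2}$ and equal to $1$ near the origin. Given $a>1$ and $\gamma\in\R$, we set
\begin{align}\label{def_b}
h=\frac{\chi}{\ell},\qquad c=-a+i\gamma,\qquad b(x)=\frac{c\,h(x)}{\bar x}=\chi(x)\,\frac{-ax+\gamma x^\perp}{|x|^2\log(1/|x|)},
\end{align}
with $h(0)=0$ and $b(0)=0$. This is a spiral sink weakened by a logarithm. Its decreasing rearrangement is comparable to $t^{-1/2}/\log(1/t)$ for small $t$. Hence $b\in L^{2,r}$ for every $r>1$, and in particular $b\in L^2$. These norms are arbitrarily small if the support of $\chi$ is small.

Fix $r_0>0$ such that $\chi=1$ and $2ah\leq1$ on $B_{2r_0}$, and introduce the weight $w=\ell^{2a}$. For $x=e^{-\ell+i\theta}\in B_{2r_0}$, the generator $L=\frac12\Delta+b\cdot\nabla$ becomes
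\begin{align}\label{gen}
L=\frac1{2w}\nabla\cdot(w\nabla)+\frac{\gamma}{|x|^2\ell}\,\partial_\theta
=\frac1{|x|^2}\Big(\frac12\partial_\ell^2+\frac12\partial_\theta^2+\frac a\ell\,\partial_\ell+\frac\gamma\ell\,\partial_\theta\Big).
\end{align}
The weight has two effects. First, the weighted analogue of $\log|x|$,
\begin{align}\label{def_s}
s(x)=(2a-1)\int_0^{|x|}\frac{dr}{r\,w(r)}=\ell(x)^{1-2a},\qquad Ls=0\ \mbox{ in }B_{2r_0}\setminus\{0\},
\end{align}
is continuous at the origin, so the diffusion can reach that point. Second,
\begin{align}\label{energy}
\int_{e^{-N}<|x|<r_0}|b|^2w\,dx\asymp N^{2a-1}\qquad\mbox{as }N\to\infty .
\end{align}
This suggests that, for two solutions at distance $e^{-N}$, the logarithm of the distance changes at a rate of order $N^{2a-1}$. Since $\sum_NN^{1-2a}<\infty$, they should separate from distance zero in finite time if the rate is positive. The proof makes this precise and determines the sign.

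\begin{defn}
A weak solution of (\ref{sde}) consists of a filtered probability space, an $(\mathcal F_t)$-Brownian motion $W$ and a continuous adapted process $X$ such that, almost surely, $\int_0^t|b(X_u)|du<\infty$ for all $t$ and (\ref{sde}) holds. It is strong if $X$ is adapted to the completed filtration of $W$. A coupled pair from $(x,y)$ consists of two weak solutions $X$, $Y$ with the same filtration and the same noise, with $X_0=x$ and $Y_0=y$. Pathwise uniqueness at $x_0$ means that $X=Y$ for every coupled pair from $(x_0,x_0)$.
\end{defn}

The same terms are used on bounded time intervals and for equations with a diffusion coefficient.

\subsection{Main results}

\begin{thm}\label{thm_main}
Let $a>1$, $\gamma\in\R$, and let $b\in L^2(\R^2)$ be given by (\ref{def_b}). For every $x_0\in\R^2$, equation (\ref{sde}) has a weak solution, which is unique in law.
\begin{itemize}
\item[(i)] If $|\gamma|>a$, then for every $x_0\in\R^2$ and every $T>0$, pathwise uniqueness fails on $[0,T]$ and there is no strong solution on $[0,T]$.
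\item[(ii)] If $|\gamma|<a$, then for every $x_0\in\R^2$, pathwise uniqueness holds and the solution is strong.
\end{itemize}
\end{thm}

The critical condition on the diffusion coefficient is also insufficient in the plane.

\begin{thm}\label{thm_sigma}
There is a bounded continuous $2\times3$ matrix field $\sigma$ on $\R^2$, smooth away from the origin, with $\frac12I\leq\sigma\sigma^{\top}\leq I$ and $\nabla\sigma\in L^2(\R^2)$, with the following property. For every starting point, the equation $dX=\sigma(X)d\mathbf W$, where $\mathbf W$ is a Brownian motion in $\R^3$, has a weak solution which is unique in law, but has no strong solution on any interval $[0,T]$.
\end{thm}

Finally, the integrability in Theorem \ref{thm_main} is optimal in the Lorentz scale.

\begin{thm}\label{thm_lorentz}
Let $1\leq r\leq\infty$. Equation (\ref{sde}) has a strong solution for every $b\in L^{2,r}(\R^2)$ and every $x_0$ if and only if $r=1$. For $b\in L^{2,1}(\R^2)$, pathwise uniqueness holds at every $x_0$.
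\end{thm}

\subsection{Remarks and discussion}

\begin{itemize}
\item[(i)] The mechanism is two-dimensional. For $d\geq3$, a logarithmic weight leaves the origin inaccessible, and the integral in (\ref{energy}) stays bounded. Remark 2.6 in the arXiv version of \cite{K21b} states, without proof, that the restriction $d\geq3$ is unnecessary when $b=0$. Theorem \ref{thm_sigma} shows that $d=2$ must be excluded in that case too.
\item[(ii)] Several ingredients are classical. The weighted form of a gradient drift underlies distorted Brownian motion \cite{AHS77}. From \cite{HY21} we take the point of view, but no estimate. Logarithmic perturbations of the planar Laplacian appear as counterexamples in elliptic theory \cite{F13,GS56}. We use an approximate Zvonkin transform \cite{Z74} and angular correctors in the spirit of \cite{BS88}. The competition between $a$ and $\gamma$ parallels the one between the gradient and solenoidal parts of isotropic stochastic flows \cite{LR02}. The proof of Theorem \ref{thm_lorentz} uses the logarithmic functional of \cite{CJ18,CD08}; a Lorentz condition in time was used in \cite{N20}.
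\item[(iii)] We do not treat $|\gamma|=a$ or $a\leq1$. The attraction is essential in our argument, which says nothing about divergence-free drifts.
\end{itemize}

Theorems \ref{thm_main}, \ref{thm_sigma} and \ref{thm_lorentz} are proved in Sections \ref{sec_2}, \ref{sec_3} and \ref{sec_4}, and uniqueness in law is proved in the Appendix. The symbols $C$, $\lesssim$ and $O(\cdot)$ involve constants that may depend on the coefficients. We use two general facts, valid for a fixed starting point. Weak existence and pathwise uniqueness imply that every solution is the same adapted functional of its noise \cite{YW71}. Strong existence and uniqueness in law imply pathwise uniqueness \cite{C02}.

\section{Equations with a spiral sink}\label{sec_2}

In this section $b$ is given by (\ref{def_b}). We first collect properties of weak solutions, and then construct a Lyapunov function for coupled pairs.

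\subsection{Weak solutions}\label{sec_2_1}

For a weak solution $X$, let $U=X/|X|$, with $U=1$ when $X=0$. Then $\beta+i\beta'=\int\bar U\,dW$ is a planar Brownian motion. Since $b(x)\cdot x=-ah(x)$,
\begin{align}\label{radial}
d|X|^2=2|X|\,d\beta+\big(2-2ah(X)\big)dt,\qquad d|X|=d\beta+\frac{1-2ah(X)}{2|X|}\,dt,
\end{align}
where the second identity holds while $X\neq0$.

\begin{lem}\label{lem_occ}
For $0<\alpha<2$ and $T>0$, every weak solution satisfies
\begin{align*}
\E\int_0^T|X_t|^{\alpha-2}dt\leq C_{\alpha,T}.
\end{align*}
The same constant works for all $x_0$, and when $h$ is replaced by any radial Borel function between $0$ and $h$.
\end{lem}

\begin{proof}
For $0<\delta<1$, the function $f_\delta=(|x|^2+\delta^2)^{\alpha/2}$ satisfies
\begin{align*}
Lf_\delta\geq\alpha\Big(\frac\alpha2-ah\Big)(|x|^2+\delta^2)^{\alpha/2-1}.
\end{align*}
Since $h(x)\to0$ as $x\to0$, we get $L(\chi f_\delta)\geq\frac{\alpha^2}4(|x|^2+\delta^2)^{\alpha/2-1}-C_\alpha$ on $\R^2$. Apply It\^o's formula to the uniformly bounded functions $\chi f_\delta$ and let $\delta\to0$.
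\end{proof}

\begin{lem}\label{lem_comp}
There is a coupled pair from every $(x,y)$. If $(X^j,Y^j,W^j)$ are coupled pairs from $(x_j,y_j)\to(x,y)$, then a subsequence converges in law, for the locally uniform topology, to a coupled pair from $(x,y)$.
\end{lem}

\begin{proof}
We allow the $j$-th pair to have the drift $b_j=ch_j/\bar x$, where $h_j$ is radial, $0\leq h_j\leq h$, and $h_j=h$ outside $B_{1/j}$. Existence then follows by taking $h_j$ smooth and zero near the origin.

By Lemma \ref{lem_occ}, $b_j(X^j)$ and $b_j(Y^j)$ are bounded in $L^{3/2}(dt\otimes\PP)$ on bounded time intervals. So the drift integrals are bounded in probability in $C^{1/3}$, and the laws are tight. By Skorokhod's representation, we may assume that a subsequence converges almost surely to some $(X,Y,W)$. Independence of the increments of the noise from the past of the triple passes to the limit. By Fatou's lemma, $X$ satisfies the bound of Lemma \ref{lem_occ}, so $X_t\neq0$ almost everywhere. Hence $b_j(X^j)\to b(X)$ almost everywhere, and in $L^1$ by uniform integrability. The same holds for $Y$, so both solve (\ref{sde}).
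\end{proof}

\begin{lem}\label{lem_hit}
For every weak solution and every $T>0$, the first zero $\tau_0$ of $X$ satisfies $\PP(\tau_0<T)>0$.
\end{lem}

\begin{proof}
Let $0<\delta<r_0$ and let $\tau'$ be the first time with $|X|\leq\delta$. Before $\tau'$, the drift of $|X|$ is at most $1/(2\delta)$. Thus $\tau'\leq T/2$ on the event $\{\beta_{T/2}<-|x_0|-T/(4\delta)\}$, which has positive probability.

Condition on $\{\tau'\leq T/2\}$, and let $\tau''$ be the first time from $\tau'$ on with $|X|\in\{0,r_0\}$. The drift of $|X|^2$ is at least $1$ in $B_{r_0}$, so $\E(\tau''-\tau')\leq r_0^2\,\PP(|X_{\tau''}|=r_0)$. By (\ref{def_s}), $s(X)$ is a bounded martingale on $[\tau',\tau'']$, so $\PP(|X_{\tau''}|=r_0)\leq s(\delta)/s(r_0)$. For small $\delta$, it follows that $X_{\tau''}=0$ and $\tau''-\tau'<T/2$ with positive probability.
\end{proof}

In the variables $\xi=(x+y)/2$ and $z=x-y$, the generator of a coupled pair is
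\begin{align*}
\A=\frac12\Delta_\xi+\frac{b(x)+b(y)}2\cdot\nabla_\xi+\big(b(x)-b(y)\big)\cdot\nabla_z .
\end{align*}
Let $r_*=\min\{|x|,|y|\}$. We call a continuous function $f$ on an open set $\mathcal O\subset\mathbb{C}^2$ \emph{admissible} if it is $C^2$ where $xy\neq0$, and $|\nabla^kf|\leq C_K\,r_*^{1/2-k}$, $k=1,2$, on each compact set $K\subset\mathcal O$.

\begin{lem}\label{lem_ito}
For a coupled pair and an admissible $f$, the formula
\begin{align*}
df(X,Y)=\A f\,dt+\nabla_\xi f\cdot dW
\end{align*}
holds up to the exit time from any compact subset of $\mathcal O$, and the stopped stochastic integral is a martingale.
\end{lem}

\begin{proof}
The set $\{xy=0\}$ has codimension two and $|\nabla f|=o(1/r_*)$, so $f\in W^{2,1}_{\rm loc}(\mathcal O)$. For $0<\alpha<2$, mollifications of $|x|^{-\alpha}$ in the plane are bounded by $C|x|^{-\alpha}$. Hence the mollifications of $f$ satisfy the admissibility bounds uniformly, and they converge with two derivatives where $xy\neq0$. In It\^o's formula for them, the drift and the density of the quadratic variation are $O(r_*^{-3/2})$. Lemma \ref{lem_occ} and dominated convergence finish the proof.
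\end{proof}

\subsection{A Lyapunov function for coupled pairs}\label{sec_2_2}

For $x\neq y$, we set
\begin{gather*}
\rho^2=\frac{|x|^2+|y|^2}2=|\xi|^2+\frac{|z|^2}4,\qquad m=\log\frac1\rho,\qquad q=\frac{|z|}\rho\leq2,\\
p=\frac{|x||y|}{\rho^2}\leq1,\qquad \varepsilon=q+\frac1m,\qquad \omega=\frac{\xi^2\,\bar z}{\rho^2\,z}.
\end{gather*}
We work in $\mathcal O=\{\rho<\rho_0,\ z\neq0\}$, where $\rho_0<r_0$ is small and will be decreased finitely many times. Derivatives are taken where $xy\neq0$. Note that $r_*\leq p\rho\leq\sqrt2\,r_*$ and that $\ell(x),\ell(y),\ell(z)\geq m-1$.

We distinguish two regions. If $q\leq1/2$, the segment $[x,y]$ lies in the annulus with radii $\rho/2$ and $2\rho$. There $p\geq1/4$, and $\zeta=z/\xi$ satisfies
\begin{align}\label{near}
|\zeta|\asymp q,\qquad|\xi|^2=\Big(1-\frac{q^2}4\Big)\rho^2,\qquad\omega=\Big(1-\frac{q^2}4\Big)\frac{\bar\zeta}\zeta .
\end{align}
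If $q>1/2$, every quantity which is $O(1/p)$ is also $O(\varepsilon/p)$.

In both regions, $|b(x)|+|b(y)|\lesssim1/(mp\rho)$ and $|b(x)-b(y)|\lesssim q/(mp\rho)$. With the notation $[f]_k=\sum_{i+j=k}\rho^i|z|^j|\nabla_\xi^i\nabla_z^jf|$, this gives
\begin{align}\label{pert}
\rho^2\Big|\A f-\frac12\Delta_\xi f\Big|\lesssim\frac1m\Big(\frac{[f]_1}p+[f]_2\Big).
\end{align}
The term $[f]_2$ is included for use in Section \ref{sec_3}. The next two lemmas use no property of $\A$ except linearity and (\ref{pert}).

\begin{lem}\label{lem_corr}
The functions $G_j=\omega^j/m^2$, $j=1,2$, and $J=\log m-\sqrt p/m^2$ are admissible in $\mathcal O$, and
\begin{align}
m^2\rho^2\A G_j&=-2j^2\omega^j+O(\varepsilon/p),\label{est_G}\\
m^2\rho^2\A J&\leq C_0-\frac14mq^2-\frac1{32}p^{-3/2}.\label{est_J}
\end{align}
\end{lem}

\begin{proof}
For $k=1,2$, differentiation gives
\begin{align}\label{derivs}
[m]_k+[\omega^j]_k\lesssim1,\qquad[\sqrt p]_k\lesssim p^{1/2-k}.
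\end{align}
These bounds imply admissibility. Together with (\ref{pert}), they also give
\begin{align*}
m^2\rho^2\A G_j=\tfrac12\rho^2\Delta_\xi\omega^j+O\big(1/(mp)\big).
\end{align*}
This proves (\ref{est_G}) for $q>1/2$. For $q\leq1/2$, use (\ref{near}), the identity $\Delta_\xi(\bar\zeta/\zeta)^j=-4j^2|\xi|^{-2}(\bar\zeta/\zeta)^j$ and the bound $\rho^k|\nabla^k_\xi q^2|\lesssim q^2$.

Next, $\rho^2\Delta_\xi m=-q^2/2$ and $\Delta_\xi\log m\leq m^{-1}\Delta_\xi m$. Since $[\log m]_k\lesssim1/m$, we obtain
\begin{align}\label{est_logm}
m^2\rho^2\A\log m\leq-\tfrac14mq^2+C/p .
\end{align}
Finally, $\log\sqrt p=m-\frac12\ell(x)-\frac12\ell(y)$, where $\ell$ is harmonic, and $\rho|\nabla_\xi\log\sqrt p|\geq\frac1{2p}-\frac32$. Therefore
\begin{align*}
\frac12\rho^2\Delta_\xi\sqrt p=\frac{\sqrt p}2\Big(\rho^2|\nabla_\xi\log\sqrt p|^2-\frac{q^2}2\Big)\geq\frac1{16}p^{-3/2}-3 .
\end{align*}
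By (\ref{pert}) and (\ref{derivs}), $m^2\rho^2\A(\sqrt p/m^2)$ differs from the left-hand side by $O(p^{-3/2}/m)$. Subtract this from (\ref{est_logm}), use $C/p\leq\frac1{64}p^{-3/2}+C'$, and take $\rho_0$ small to get (\ref{est_J}).
\end{proof}

\begin{lem}\label{lem_F}
Let $H$ be a real admissible function in $\mathcal O$ such that
\begin{align}\label{hyp_H}
\big|H-\log|z|\big|\lesssim\log m,\qquad m^2\rho^2\A H=\lambda+\re(c_1\omega+c_2\omega^2)+O(\varepsilon/p)
\end{align}
with constants $c_1,c_2\in\mathbb{C}$ and $\lambda\in\R\setminus\{0\}$. If $\rho_0$ is small, there are $\kappa>0$ and an admissible $F$ such that, in $\mathcal O$,
\begin{gather}
\frac12\ell(z)\leq\sgn(\lambda)F\leq2\ell(z),\qquad\A F\leq-\frac{\kappa\,p^{-3/2}}{m^2\rho^2},\label{est_F}\\
|\nabla_\xi F|\leq|\nabla_\xi H|+\frac{C}{m\rho\sqrt p}.\label{grad_F}
\end{gather}
\end{lem}

\begin{proof}
Choose $\eta>0$ with $\eta C_0\leq|\lambda|/2$ and set
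\begin{align*}
F=-\sgn(\lambda)\Big(H+\re\Big(\frac{c_1}2G_1+\frac{c_2}8G_2\Big)\Big)+\eta J.
\end{align*}
Then $\sgn(\lambda)F=\ell(z)+O(\log m)$. As $\ell(z)\geq m-1$, the first part of (\ref{est_F}) holds for small $\rho_0$. The bound (\ref{grad_F}) follows from (\ref{derivs}). By Lemma \ref{lem_corr}, the terms containing $\omega$ cancel, and
\begin{align*}
m^2\rho^2\A F\leq-\frac{|\lambda|}2+\frac{C\varepsilon}p-\frac\eta4mq^2-\frac\eta{32}p^{-3/2}.
\end{align*}
Young's inequality gives
\begin{align*}
\frac{C\varepsilon}p\leq\frac\eta{64}p^{-3/2}+C_\eta\varepsilon^3\leq\frac\eta{64}p^{-3/2}+C_\eta'\Big(q^2+\frac1m\Big).
\end{align*}
For large $m$, the last term is at most $\frac{|\lambda|}2+\frac\eta4mq^2$. So we can take $\kappa=\eta/64$.
\end{proof}

It remains to find $H$. This is the step where $a$ and $\gamma$ compete.

\begin{lem}\label{lem_H}
There is an admissible $H$ satisfying (\ref{hyp_H}) with $\lambda=(\gamma^2-a^2)/2$, $c_1=0$ and $c_2=c^2/2$. Moreover, $|\nabla_\xi H|\lesssim1/(m\rho\sqrt p)$.
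\end{lem}

\begin{proof}
By (\ref{gen}), for $\mu\in\mathbb{C}$,
\begin{align*}
L(x\ell^\mu)=\frac1{\bar x}\Big((c-\mu)\ell^{\mu-1}+\frac12\mu(\mu+2a-1)\ell^{\mu-2}\Big).
\end{align*}
Define $\Phi(0)=0$ and
\begin{align*}
\Phi(x)=x\,g(\ell(x)),\qquad g(\ell)=\ell^c-\frac12c(c+2a-1)\ell^{c-1}.
\end{align*}
Then $L\Phi$ is a constant multiple of $\ell^{c-3}/\bar x$, and the Wirtinger derivatives of $\Phi$ are
\begin{align*}
\partial\Phi=g(\ell)-\frac12g'(\ell),\qquad\bar\partial\Phi=-\frac x{2\bar x}\,g'(\ell).
\end{align*}
Let
\begin{align*}
D=\Phi(x)-\Phi(y),\qquad P=\partial\Phi(x)-\partial\Phi(y),\qquad Q=\bar\partial\Phi(x)-\bar\partial\Phi(y),
\end{align*}
and put $H=\log|D|$. We show below that
\begin{align}\label{est_D}
D=m^cz\,\big(1+O(1/m)\big).
\end{align}
Since $|m^c|=m^{-a}$, this gives the first part of (\ref{hyp_H}). It also gives admissibility, because $\nabla\Phi$ is bounded and $|\nabla^2\Phi|\lesssim1/|x|$. From $\Delta=4\partial\bar\partial$ we have
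\begin{align}\label{AH}
\A H=\re\Big(\frac{L\Phi(x)-L\Phi(y)}D-\frac{2PQ}{D^2}\Big),\qquad|\nabla_\xi H|\leq\frac{|P|+|Q|}{|D|}.
\end{align}

\emph{The region $q\leq1/2$.} On $[x,y]$ we have $\ell=m+O(1)$. Thus $\partial\Phi=m^c(1+O(1/m))$ and $\bar\partial\Phi=O(m^{-a-1})$ there, and integration along the segment gives (\ref{est_D}). In the same way, $|L\Phi(x)-L\Phi(y)|\lesssim m^{-a-3}\rho^{-2}|z|$, so the first quotient in (\ref{AH}) is $O(m^{-3}\rho^{-2})$. From $x=\xi(1+\zeta/2)$ and $y=\xi(1-\zeta/2)$ we get
\begin{align*}
\ell(x)-\ell(y)=-\frac{\zeta+\bar\zeta}2+O(q^2),\qquad\frac x{\bar x}-\frac y{\bar y}=\frac\xi{\bar\xi}\,(\zeta-\bar\zeta)+O(q^2).
\end{align*}
Consequently,
\begin{align*}
P=-\frac c2m^{c-1}\big(\zeta+\bar\zeta+O(q\varepsilon)\big),\qquad
Q=-\frac c2m^{c-1}\frac\xi{\bar\xi}\big(\zeta-\bar\zeta+O(q\varepsilon)\big).
\end{align*}
Using $z=\xi\zeta$, (\ref{est_D}) and (\ref{near}), we find
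\begin{align*}
\frac{2PQ}{D^2}=\frac{c^2}{2m^2|\xi|^2}\Big(1-\frac{\bar\zeta^2}{\zeta^2}+O(\varepsilon)\Big)=\frac{c^2}{2m^2\rho^2}\big(1-\omega^2+O(\varepsilon)\big).
\end{align*}
As $-\re c^2=\gamma^2-a^2$, both assertions follow from (\ref{AH}).

\emph{The region $q>1/2$.} For $\ell\geq m-1$,
\begin{align*}
|g'(\ell)|\lesssim m^{-a-1},\qquad|g(\ell)-m^c|\lesssim m^{-a-1}(1+|\ell-m|).
\end{align*}
Moreover, $1+|\ell(x)-m|\lesssim(\rho/|x|)^{1/2}\lesssim p^{-1/2}$, and likewise for $y$. Hence $|D-m^cz|\lesssim m^{-a-1}\rho$, which is (\ref{est_D}). We also get
\begin{align*}
|P|\lesssim\frac{m^{-a-1}}{\sqrt p},\qquad|Q|\lesssim m^{-a-1},\qquad|L\Phi(x)|+|L\Phi(y)|\lesssim\frac{m^{-a-3}}{p\rho}.
\end{align*}
Now (\ref{AH}) gives the gradient bound and $m^2\rho^2|\A H|\lesssim1/p$, which suffices in this region.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}\label{sec_2_3}

Weak existence is contained in Lemma \ref{lem_comp}, and uniqueness in law is proved in the Appendix. For $|\gamma|\neq a$, let $F$ be given by Lemmas \ref{lem_F} and \ref{lem_H}. We now decrease $r_0$ so that $2r_0<\rho_0$. For a coupled pair we write $Z=X-Y$.

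\begin{proof}[Proof of (i)]
Here $\lambda>0$. Fix $T>0$ and $N$ with $e^{-N}<r_0$. We claim that every coupled pair from $(0,y)$ with $0<|y|<e^{-N}$ satisfies
\begin{align}\label{split}
\PP\Big(\sup_{t\leq T}|Z_t|<e^{-N}\Big)\leq C\Big(1+\frac1T\Big)N^{2-2a},
\end{align}
where $C$ does not depend on $y$, $N$ or $T$. Let $\tau_*$ be the first time with $|X|=r_0$. For $M\geq N$, let
\begin{align*}
\tau_M=T\wedge\tau_*\wedge\inf\{t:|Z_t|\geq e^{-M}\}.
\end{align*}
These times are non-increasing in $M$ and vanish for $M\geq\ell(y)$. Up to $\tau_N$ we have $\rho\leq2r_0<\rho_0$.

\emph{Step 1.} For $0<\delta<|y|$, let $\tau^\delta$ be the first time with $|Z|=\delta$. By Lemma \ref{lem_ito} and (\ref{est_F}),
\begin{align*}
F(X_t,Y_t)+\kappa\int_0^t\frac{du}{m^2\rho^2}
\end{align*}
is a non-negative supermartingale when stopped at $\tau_N\wedge\tau^\delta$. Hence $\PP(\tau^\delta\leq\tau_N)\leq2F(0,y)/\log(1/\delta)$, and $Z$ does not vanish on $[0,\tau_N]$. Apply optional stopping at $\tau_{2M}\wedge\tau^\delta$ and $\tau_M\wedge\tau^\delta$. If these two times differ, then $|Z|\geq e^{-2M}$ at the first one, so $F\leq4M$ there. Letting $\delta\to0$, we obtain
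\begin{align}\label{budget}
\E\int_{\tau_{2M}}^{\tau_M}\frac{dt}{m^2\rho^2}\leq\frac{4M}\kappa .
\end{align}

\emph{Step 2.} We now use the weight, through the function $s$ of (\ref{def_s}). Let $\psi$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. The function $s_M=s\,\psi(\ell/M)$ is smooth in $B_{2r_0}$. By (\ref{gen}) and (\ref{def_s}),
\begin{align*}
|s-s_M|\lesssim M^{1-2a},\qquad|Ls_M|\lesssim M^{-1-2a}|x|^{-2}\,\mathbf 1_{\{M/2\leq\ell\leq M\}}.
\end{align*}
If $t<\tau_M$ and $\ell(X_t)\leq M$, then $|Z_t|\leq|X_t|$, so $\rho\leq2|X_t|$ and $m\leq M+1$. Therefore $|Ls_M(X_t)|\lesssim M^{1-2a}(m\rho)^{-2}$ for $t<\tau_M$. It\^o's formula for $s_M(X)$ and (\ref{budget}) yield
\begin{align*}
\E\,s(X_{\tau_M})-\E\,s(X_{\tau_{2M}})\lesssim M^{2-2a}.
\end{align*}
We sum over $M=2^kN$, $k\geq0$. Since $a>1$ and $s(X_0)=0$, this gives
\begin{align*}
\E\,s(X_{\tau_N})\lesssim N^{2-2a}.
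\end{align*}
In particular, $\PP(\tau_N=\tau_*)\lesssim N^{2-2a}$. In $B_{r_0}$ we have $L|x|^2\geq1$ and $|x|^2\lesssim s(x)$, so also $\E\tau_N\lesssim N^{2-2a}$. On the event in (\ref{split}), either $\tau_N=\tau_*$ or $\tau_N=T$. This proves (\ref{split}).

\emph{Step 3.} Let $y\to0$. By Lemma \ref{lem_comp}, a sequence of coupled pairs from $(0,y)$ converges in law to a coupled pair $(X',Y',W')$ from $(0,0)$. The event in (\ref{split}) is open in path space, so the limit satisfies (\ref{split}) for all $T$ and all large $N$. Letting $N\to\infty$, we conclude that, almost surely, $X'$ and $Y'$ agree on no interval $[0,T]$ with $T>0$.

For a general $x_0$, take an independent weak solution $(X,W)$ from $x_0$, with first zero $\tau_0$. By the usual concatenation at a stopping time (Section 6.1 in \cite{SV79}),
\begin{align*}
(X,X,W)_{t\wedge\tau_0}+(X',Y',W')_{(t-\tau_0)^+}
\end{align*}
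is a coupled pair from $(x_0,x_0)$. On $\{\tau_0<T\}$, its two components differ somewhere in $[0,T]$. This event has positive probability by Lemma \ref{lem_hit}, so pathwise uniqueness fails on $[0,T]$. Since uniqueness in law holds on $[0,T]$, there is no strong solution on $[0,T]$ by \cite{C02}.
\end{proof}

\begin{proof}[Proof of (ii)]
Here $\lambda<0$. By (\ref{grad_F}) and Lemma \ref{lem_H}, $|\nabla_\xi F|^2\lesssim p^{-1}(m\rho)^{-2}$. In view of (\ref{est_F}), we can fix $\alpha\in(0,1)$ so small that $V=e^{\alpha F}$ satisfies
\begin{align*}
\A V=\alpha V\Big(\A F+\frac\alpha2|\nabla_\xi F|^2\Big)\leq0,\qquad|z|^{2\alpha}\leq V\leq|z|^{\alpha/2}.
\end{align*}
Set $V=0$ for $z=0$. Let $f$ be smooth and convex, with $f=0$ on $[0,1]$ and $f'=1$ on $[2,\infty)$. The function $V_\delta=\delta f(V/\delta)$ vanishes near $\{z=0\}$, so it is admissible in $\{\rho<\rho_0\}$. Moreover,
\begin{align*}
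\A V_\delta\lesssim V\,\mathbf 1_{\{V\leq2\delta\}}\,|\nabla_\xi F|^2\lesssim\frac{\delta^{1/2}\rho^{\alpha/4}}{p\rho^2}\leq\delta^{1/2}\,r_*^{\alpha/4-2}.
\end{align*}
Consider a coupled pair from $(0,0)$, stopped when $\rho=\rho_0/2$. Lemmas \ref{lem_ito} and \ref{lem_occ} give $\E V_\delta\leq C_t\,\delta^{1/2}$ at time $t$. As $\delta\to0$, we find that $X=Y$ up to the stopping time, which is positive.

Now take any coupled pair from $(x_0,x_0)$ and let $\tau=\inf\{t:X_t\neq Y_t\}$. On $\{\tau<\infty,\ X_\tau=0\}$, we restart at $\tau$ and see that the solutions agree for some time after $\tau$. On $\{\tau<\infty,\ X_\tau\neq0\}$ the same is true, because $b$ is locally Lipschitz away from the origin. Hence $\tau=\infty$ almost surely, and the solution is strong by \cite{YW71}.
\end{proof}

\section{Equations without drift}\label{sec_3}

In this section, we produce the radial motion (\ref{radial}) by reducing the tangential diffusion, and we replace the rotation by a tangential noise.

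\begin{proof}[Proof of Theorem \ref{thm_sigma}]
Fix $a>1$ and choose $\chi$ with support so small that $2ah+h^2\leq1/2$. Let
\begin{align*}
e(x)=\frac{ix}{|x|},\qquad\vartheta=1-\sqrt{1-2ah-h^2},\qquad\sigma=\big(I-\vartheta\,e\otimes e,\ \ he\big),
\end{align*}
with $\sigma(0)=(I,0)$. Then $\sigma$ is continuous, it is constant outside $B_{1/2}$, and $\sigma\sigma^\top=I-2ah\,e\otimes e$. Near the origin,
\begin{align}\label{est_sigma}
|\sigma-\sigma(0)|\lesssim\frac1\ell,\qquad|\nabla\sigma|\lesssim\frac1{|x|\ell},\qquad|\nabla\vartheta|+|\nabla h|\lesssim\frac1{|x|\ell^2}.
\end{align}
In particular, $\nabla\sigma\in L^2$. Write $\mathbf W=(W,W^3)$ with $W$ complex. The equation reads
\begin{align}\label{sde2}
dX=\Big(1-\frac\vartheta2\Big)dW-\frac\vartheta2\,e^2\,d\bar W+he\,dW^3 .
\end{align}
Its generator agrees with $L$ on radial functions, and (\ref{radial}) holds. Hence Lemmas \ref{lem_occ}, \ref{lem_hit} and \ref{lem_ito} remain valid with the same proofs, where $\A$ and the martingale part are now those of a coupled pair for (\ref{sde2}). Lemma \ref{lem_comp} is the standard existence and stability theorem for martingale problems with bounded continuous coefficients \cite{SV79}. Uniqueness in law is proved in the Appendix.

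By (\ref{est_sigma}), the diffusion coefficient of $\xi$ is $\sigma(0)+O(1/m)$, and that of $z$ is $O(q/m)$. So (\ref{pert}) holds. We verify (\ref{hyp_H}) for $H=\log|z|$. Let $A_1$, $A_2$, $A_3$ be the differences between the values at $x$ and at $y$ of $-\vartheta/2$, $-\vartheta e^2/2$ and $he$. Then $dZ=A_1dW+A_2d\bar W+A_3dW^3$, and
\begin{align*}
\A H=-\re\frac{4A_1A_2+A_3^2}{2z^2}.
\end{align*}
Since $|A_k|\lesssim q/m$, the function $m^2\rho^2\A H$ is bounded, which suffices for $q>1/2$. For $q\leq1/2$, (\ref{est_sigma}) and the expansion $e(x)-e(y)=\frac{i\xi}{2|\xi|}(\zeta-\bar\zeta)+O(q^2)$ give
\begin{align*}
|A_1|\lesssim\frac q{m^2},\qquad\frac{A_3}z=\frac i{2m|\xi|}\Big(1-\frac{\bar\zeta}\zeta+O(\varepsilon)\Big).
\end{align*}
Thus $m^2\rho^2\A H=\frac18\re(1-\omega)^2+O(\varepsilon)$, and (\ref{hyp_H}) holds with $\lambda=1/8>0$.

Lemma \ref{lem_F} now provides $F$. The proof of Theorem \ref{thm_main}(i) used only (\ref{est_F}), the lemmas of Section \ref{sec_2_1}, uniqueness in law, and the action of $L$ on radial functions. It therefore applies to (\ref{sde2}) without change.
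\end{proof}

\section{Drifts in Lorentz spaces}\label{sec_4}

\begin{proof}[Proof of Theorem \ref{thm_lorentz}]
For $r>1$, Theorem \ref{thm_main}(i) gives a counterexample. Let $b\in L^{2,1}$. Weak solutions exist from every point for drifts in $L^d(\R^d)$, $d\geq2$, by \cite{K21a}. So it suffices to prove pathwise uniqueness.

For $\mu\geq1$, let $\mathcal R=(\mu-\frac12\Delta)^{-1}$. Its kernel $\Gamma$ satisfies $|\nabla\Gamma|\lesssim|x|^{-1}e^{-\sqrt\mu|x|}$ and $\|\Gamma\|_{L^n}\lesssim n$ for $n\geq2$. Since $|x|^{-1}\in L^{2,\infty}$, the map $\mathcal R:L^{2,1}\to C_b^1$ is bounded uniformly in $\mu$. So is $\nabla\mathcal R:L^{4/3}\to L^4$, by the Hardy--Littlewood--Sobolev inequality.

Let $Sf=b\cdot\nabla\mathcal Rf$. We split $b$ into a bounded part and a part with small $L^{2,1}$ norm, and use $\|\nabla\Gamma\|_{L^1}\lesssim\mu^{-1/2}$. This allows us to fix $\mu$ such that $\||\nabla\Gamma|*|b|\|_\infty\leq1/4$ and $S$ has norm at most $1/4$ on $L^{2,1}$ and on $L^{4/3}$. By Fubini's theorem, the same bound holds on $L^1$. By interpolation, $(1-S)^{-1}$ is bounded on $L^p$ uniformly for $1\leq p\leq4/3$.

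\emph{Step 1.} Let $X$ be any weak solution. Put
\begin{align*}
\tau_n=n\wedge\inf\Big\{t:\int_0^t|b(X_u)|du\geq n\Big\},\qquad\nu_n(f)=\E\int_0^{\tau_n}e^{-\mu t}f(X_t)dt .
\end{align*}
For $f\in C_c^\infty$, It\^o's formula for $e^{-\mu t}\mathcal Rf(X_t)$ gives
\begin{align}\label{kry}
|\nu_n(f)|\leq2\|\mathcal Rf\|_\infty+\|\nabla\mathcal Rf\|_\infty\,\nu_n(|b|).
\end{align}
As $\nu_n(|b|)\leq n$, the measure $\nu_n$ has a density in $L^{2,\infty}$, and (\ref{kry}) extends to $f\in L^{2,1}$. Taking $f=|b|$ bounds $\nu_n(|b|)$ uniformly in $n$. Hence $\nu=\lim_n\nu_n$ satisfies $\nu(|f|)\lesssim\|f\|_{L^{2,1}}$.

By approximation, It\^o's formula now holds for all functions in $\mathcal R(L^{2,1})$. For $f\in L^{2,1}$ and $v=\mathcal R(1-S)^{-1}f$, it reads
\begin{align}\label{ito_v}
dv(X)=(\mu v-f)(X)\,dt+\nabla v(X)\cdot dW.
\end{align}
Thus $\nu(f)=v(x_0)$, and H\"older's inequality gives
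\begin{align}\label{kry_p}
|\nu(f)|\lesssim\frac{\|f\|_{L^p}}{p-1},\qquad f\in L^1\cap L^\infty,\quad1<p\leq\frac43 .
\end{align}

\emph{Step 2.} Let $u=\mathcal R(1-S)^{-1}b$, defined componentwise. Then $u=\mathcal R(b+b\cdot\nabla u)$, so $\|\nabla u\|_\infty\leq1/3$ and $\nabla^2u\in L^2$. By the pointwise maximal inequality for Sobolev functions, there is $k\in L^1$ such that
\begin{align*}
|\nabla u(x)-\nabla u(y)|^2\leq|x-y|^2\big(k(x)+k(y)\big)
\end{align*}
for $x,y$ outside a null set. For a coupled pair from $(x_0,x_0)$, the process $\widetilde Z=X+u(X)-Y-u(Y)$ satisfies $|\widetilde Z|\asymp|X-Y|$. By (\ref{ito_v}),
\begin{align*}
d\widetilde Z=\mu\big(u(X)-u(Y)\big)dt+\big(\nabla u(X)-\nabla u(Y)\big)dW .
\end{align*}
For $N\geq3$ and $K>0$, set $f=\min\{e^{2N},k\mathbf 1_{\{k>K\}}\}$. It\^o's formula gives
\begin{align*}
\E\log\big(1+e^{2N}|\widetilde Z_T|^2\big)\lesssim(1+K)T+\E\int_0^T\big(f(X_t)+f(Y_t)\big)dt .
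\end{align*}
Apply (\ref{kry_p}) with $p=1+1/N$, for which $\|f\|_{L^p}^p\leq e^2\|k\mathbf 1_{\{k>K\}}\|_{L^1}$. Dividing by $N$ and letting $N\to\infty$, we get
\begin{align*}
\PP(X_T\neq Y_T)\leq C_T\|k\mathbf 1_{\{k>K\}}\|_{L^1}.
\end{align*}
The right-hand side tends to zero as $K\to\infty$. Hence $X=Y$.
\end{proof}

\section{Appendix}

We prove uniqueness in law for (\ref{sde}) with the drift (\ref{def_b}), and for (\ref{sde2}). The argument is a skew-product decomposition, and it applies on any time interval.

Let $R=|X|$. By (\ref{radial}), $R^2$ solves a scalar equation with diffusion coefficient $v\mapsto2\sqrt v$. Its drift is non-increasing near zero and Lipschitz elsewhere, hence one-sided Lipschitz. The difference of two solutions with the same noise has no local time at zero, because the diffusion coefficient is $\frac12$-H\"older (Section IX.3 in \cite{RY99}). Tanaka's formula and Gronwall's inequality give pathwise uniqueness. By \cite{YW71}, $R$ is a fixed functional of $\beta$.

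Consider (\ref{sde}) and let $\mathcal G_t=\mathcal F_t\vee\sigma(\beta)$. Then $R$ is $\mathcal G_0$-measurable and $\beta'$ is a $(\mathcal G_t)$-Brownian motion. While $R>0$, the polar angle satisfies $d\theta=\gamma hR^{-2}dt+R^{-1}d\beta'$. For $t'<t$ and $n\in\mathbb{Z}\setminus\{0\}$, it follows that
\begin{align}\label{angle}
\E\big[U_t^n\,\big|\,\mathcal G_{t'}\big]=U_{t'}^n\exp\int_{t'}^t\Big(in\gamma h(R_u)-\frac{n^2}2\Big)\frac{du}{R_u^2}\qquad\mbox{on }\Big\{\min_{[t',t]}R>0\Big\}.
\end{align}
Suppose instead that $R_t>0$ and that $R$ has a last zero $t_0$ in $[t',t]$. For small $v>0$, integrate (\ref{radial}) from the last time in $[t_0,t_0+v]$ at which $R\leq\sqrt v$. With L\'evy's modulus of continuity, this gives
\begin{align*}
R_{t_0+v}\leq\frac32\sqrt v+\operatorname*{osc}_{[t_0,t_0+v]}\beta=O\Big(\sqrt{v\log(1/v)}\Big).
\end{align*}
Hence $\int_{t_0}^tR_u^{-2}du=\infty$. The time $t_0$ is $\mathcal G_0$-measurable. Applying (\ref{angle}) from rational times decreasing to $t_0$, we obtain $\E[U_t^n\,|\,\mathcal G_{t'}]=0$ on this event.

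In all cases, the conditional law of $X_t$ given $\mathcal G_{t'}$ is therefore a fixed function of $R$ and $X_{t'}$. This determines the finite-dimensional distributions of $X$.

For (\ref{sde2}), the angle satisfies $d\theta=\sqrt{1-2ah}\,R^{-1}d\beta''$, where
\begin{align*}
d\beta''=\frac{(1-\vartheta)\,d\beta'+h\,dW^3}{\sqrt{1-2ah}}
\end{align*}
and $(\beta,\beta'')$ is a planar Brownian motion. Since $1-2ah\geq1/2$, the same argument applies.

\end{document}
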